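\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Classification for nonlocal critical problems]{Classification of positive solutions to nonlocal critical problems with the Hardy-Leray potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all the positive solutions of
\[
(-\Delta)^s u=\vartheta\frac{u}{|x|^{2s}}+u^{2_s^*-1}\quad\text{in }\R^N\setminus\{0\},
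\]
for $0<s<1$, $N>2s$ and every $\vartheta$ between zero and the Hardy constant. Up to dilations, they are one solution of finite energy, one homogeneous solution and a one-parameter family of Delaunay type. In particular the finite energy solution is unique, as had been conjectured. We also find its two-term expansion at zero and at infinity.

The main tool is a Pohozaev type estimate, which we read off from the symbol of the operator in logarithmic variables. It applies as well to Hardy-Sobolev nonlinearities and, for the integral form of the equation, to all orders $0<s<2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the positive solutions of the doubly critical equation
\begin{equation}\label{P}
(-\Delta)^s u=\vartheta\frac{u}{|x|^{2s}}+u^{2_s^*-1}\quad\text{in }\R^N\setminus\{0\},
\end{equation}
where $0<s<1$, $N>2s$, $2_s^*:=\frac{2N}{N-2s}$ and $0<\vartheta<\Lambda_{N,s}$. The operator $(-\Delta)^s$ has symbol $|\xi|^{2s}$, and $\Lambda_{N,s}$ is the best constant in the Hardy inequality
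\[
\Lambda_{N,s}\int_{\R^N}\frac{u^2}{|x|^{2s}}\,dx\le\int_{\R^N}|\xi|^{2s}|\hat u|^2\,d\xi=:\|u\|_{\dot H^s}^2,\qquad u\in C_0^\infty(\R^N).
\]
The completion of $C_0^\infty(\R^N)$ in this norm is the energy space $\dot H^s(\R^N)\subset L^{2_s^*}(\R^N)$. We set
\begin{equation}\label{Psi}
a:=\frac{N-2s}2,\qquad b:=\frac{N+2s}2,\qquad
\Psi(z):=2^{2s}\,\frac{\Gamma(\frac{b+z}2)\Gamma(\frac{b-z}2)}{\Gamma(\frac{a+z}2)\Gamma(\frac{a-z}2)}.
\end{equation}
On $[0,a]$ the function $\Psi$ decreases from $\Lambda_{N,s}$ to $0$. Hence we can define $\sigma\in(0,a]$, $\alpha$ and $\eta$ by
\[
\Psi(\sigma)=\vartheta,\qquad \alpha:=a-\sigma,\qquad \eta:=\sigma/a .
\]
Equation \eqref{P} is invariant under the dilations $u\mapsto r^au(r\,\cdot)$, $r>0$. Our notion of solution does not require finite energy.

\begin{definition}\label{def}
A positive solution of \eqref{P} is a function $u\in L^\infty_{\rm loc}(\R^N\setminus\{0\})$ such that $u\ge0$, $u\not\equiv0$, $(1+|x|)^{-N-2s}u\in L^1(\R^N)$ and
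\[
\int_{\R^N}u\,(-\Delta)^s\varphi\,dx=\int_{\R^N}\Big(\vartheta\frac u{|x|^{2s}}+u^{2_s^*-1}\Big)\varphi\,dx
\quad\text{for all }\varphi\in C_0^\infty(\R^N\setminus\{0\}).
\]
\end{definition}

For $s=1$, Terracini \cite{Te} proved that the positive finite energy solution is unique up to dilations, and that it is a multiple of
\[
W(x):=\big(|x|^{1-\eta}(1+|x|^{2\eta})\big)^{-a}.
\]
In that case radial solutions solve a second order ODE. Its phase plane also describes the singular solutions, as in the work of Caffarelli, Gidas and Spruck \cite{CGS} for $\vartheta=0$.

In the nonlocal case with $\vartheta=0$, Chen, Li and Ou \cite{CLO} and Li \cite{Li} showed that the solutions without singularity are the \emph{bubbles}
\begin{equation}\label{bubble}
C_{N,s}\Big(\frac r{r^2+|x-x_0|^2}\Big)^{a},\qquad r>0,\ x_0\in\R^N .
\end{equation}
Singular solutions are radial \cite{CJSX}, and examples that are periodic in the variable $\log|x|$ were built in \cite{DDGW}. Their classification is very recent. It was obtained in \cite{ADORW} for $s$ close to $1$, and by Jin, Liao and Xiong \cite{JLX} and Bogo \cite{Bo} for $s=1/2$. A companion paper of \cite{JLX} covers $0<s<1$ and $N\ge2$; see \cite[Section 1]{JLX} and \cite[Section 1.2]{Ko}. Integer orders are treated in \cite{FK,Ko}.

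For $\vartheta>0$ and $0<s<1$, Dipierro, Montoro, Peral and Sciunzi \cite{DMPS} proved that \eqref{P} has positive weak solutions in $\dot H^s(\R^N)$, that they are all radial, and that each of them satisfies
\begin{equation}\label{DMPS}
c\,W\le u\le C\,W\quad\text{in }\R^N\setminus\{0\}
\end{equation}
for some $c,C>0$. In particular they are solutions in the sense of Definition \ref{def}. The existence of the limit of $|x|^\alpha u$ at the origin is also known, see \cite{FF,GRSZ}. No formula for these solutions is available, and their uniqueness is stated as a conjecture in \cite[Section 4]{MMO}. For the related equation \eqref{Pbeta} below, uniqueness was proved among minimizers \cite{MN,ADG} and, when $\vartheta=0$, among radial solutions of Morse index one \cite{ABQ}. Nondegeneracy was proved in \cite{DGK}.

Our first result settles the conjecture.

\begin{theorem}\label{th:unique}
Let $0<s<1$, $N>2s$ and $0<\vartheta<\Lambda_{N,s}$. There is a radial function $U$, with $U(x)=|x|^{2s-N}U(x/|x|^2)$, such that the positive solutions of \eqref{P} in $\dot H^s(\R^N)$ are exactly the functions $r^aU(r\,\cdot)$, $r>0$.
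\end{theorem}

We obtain it from a description of all the solutions, of finite energy or not. With $p=2_s^*-1$, let
\begin{equation}\label{vstar}
v_*:=(\Lambda_{N,s}-\vartheta)^{\frac1{p-1}},\qquad h_*:=-\frac{p-1}{2(p+1)}\,v_*^{p+1}.
\end{equation}

\begin{theorem}\label{th:class}
Let $0<s<1$, $N>2s$ and $0<\vartheta<\Lambda_{N,s}$. The positive solutions of \eqref{P} are exactly the functions
\[
u(x)=|x|^{-a}\,v(\log|x|+\tau),\qquad\tau\in\R,
\]
where $v$ is one of the following positive profiles:
\begin{itemize}
\item[(i)] the constant $v_*$;
\item[(ii)] for each $h\in(h_*,0)$, one even periodic function $v_h$, with least period $T_h$ and $v_h'<0$ in $(0,T_h/2)$;
\item[(iii)] one even function $Q$, with $Q'<0$ in $(0,\infty)$ and $Q(t)\to0$ as $|t|\to\infty$.
\end{itemize}
No two of these profiles are translates of each other. The period $T_h$ and, locally uniformly, the profile $v_h$ depend continuously on $h$. As $h\downarrow h_*$, $v_h\to v_*$ uniformly. As $h\uparrow0$, $T_h\to\infty$ and $v_h\to Q$ locally uniformly.
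\end{theorem}

The parameter $h$ is the value of the conserved energy \eqref{energy}. The proof works in the wider range
\begin{equation}\label{range}
N\ge1,\quad 0<s<\min\Big\{2,\frac N2\Big\},\quad 0\le\vartheta<\Lambda_{N,s},\quad 0\le\beta<2s,\quad p:=\frac{b-\beta}a,
\end{equation}
for the equation
\begin{equation}\label{Pbeta}
(-\Delta)^su=f(x,u):=\vartheta\frac u{|x|^{2s}}+\frac{u^p}{|x|^\beta}\quad\text{in }\R^N\setminus\{0\}.
\end{equation}
For $s<1$ this is the Euler-Lagrange equation of the fractional Caffarelli-Kohn-Nirenberg inequality in its Hardy form, see \cite{DGK}, and we read Definition \ref{def} with the right hand side $f(x,u)$. If $\kappa|x|^{2s-N}$ is the fundamental solution of $(-\Delta)^s$, the integral form of \eqref{Pbeta} is
\begin{equation}\label{I}
u(x)=\kappa\int_{\R^N}\frac{f(y,u(y))}{|x-y|^{N-2s}}\,dy,\qquad x\ne0.
\end{equation}
For $s<1$ the two forms are equivalent, by Lemma \ref{lem:rep}.

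\begin{theorem}\label{th:general}
Assume \eqref{range}, and define $v_*$ and $h_*$ by \eqref{vstar}. Then the conclusions of Theorem \ref{th:class} hold for the positive solutions $u\in C(\R^N\setminus\{0\})$ of \eqref{I}, except that for $\vartheta=\beta=0$ the bubbles \eqref{bubble} with $x_0\neq0$ must be added to the list.
\end{theorem}

To our knowledge this is new for every $s\ne1$ when $(\vartheta,\beta)\ne(0,0)$. For $1<s<2$ it is new also when $\vartheta=\beta=0$.

The global part of the proof has the structure of the Hamiltonian method of Jin, Liao and Xiong \cite{JLX}. Differences of solutions lie in a two-dimensional space with a nondegenerate Wronskian, so energy levels are locally single orbits, and the orbits are counted by continuation from the constant. Two ingredients are different.

The first is the linear theory. In \cite{JLX} it rests on a sharp pointwise bound for the solutions and on the Robin spectrum of the harmonic extension. We use neither. We show instead that $(i\xi-s)\Psi(\frac N2+i\xi)$ has positive real part, which gives an estimate for potentials of arbitrary size (Proposition \ref{prop:iso}). The underlying multiplier is the radial derivative, as in the monotonicity formulas of Cabr\'e and Sire \cite{CS} and of Frank, Lenzmann and Silvestre \cite{FLS}. For $s=1/2$ the same exponential weight occurs in \cite{JLX,Bo}.

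The second is the zero energy level. For $\vartheta=\beta=0$ it is known in advance, by \eqref{bubble}. Here its description is the uniqueness conjecture itself, and we obtain it from a discrete convexity property of small solutions (Lemma \ref{lem:zero}).

Finally, we sharpen \eqref{DMPS}.

\begin{theorem}\label{th:asym}
Let $U$ be as in Theorem \ref{th:unique} and $p=2_s^*-1$. There is $\eps>0$ such that
\begin{align*}
U(x)&=|x|^{-\alpha}\big(A-B|x|^{2s\eta}+O(|x|^{2s\eta+\eps})\big)&&\text{as }x\to0,\\
U(x)&=|x|^{\alpha+2s-N}\big(A-B|x|^{-2s\eta}+O(|x|^{-2s\eta-\eps})\big)&&\text{as }|x|\to\infty,
\end{align*}
where
\[
A=\frac1{|\mathbb S^{N-1}|\,|\Psi'(\sigma)|}\int_{\R^N}\frac{U^p}{|x|^{\alpha}}\,dx>0,\qquad B=\frac{A^p}{\vartheta-\Psi(p\sigma)}>0 .
\]
\end{theorem}

The first correction in $W$ has order $|x|^{2\eta}$, not $|x|^{2s\eta}$. So, in contrast with the local case, no multiple of $W$ solves \eqref{P}.

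\medskip
\noindent The plan of the paper is the following. In Section \ref{sec:sym} we prove radial symmetry and reduce the problem to the real line. Section \ref{sec:lin} contains the linear theory. In Section \ref{sec:class} we prove Theorems \ref{th:class} and \ref{th:general}. In Section \ref{sec:asym} we study the decay of $Q$ and prove Theorems \ref{th:unique} and \ref{th:asym}.

\medskip
\noindent{\bf Notation.} From now on \eqref{range} is assumed. The letter $C$ stands for positive constants whose value may change. We put
\[
g(v):=\vartheta v+v^p,\qquad F(v):=\int_0^vg,
\]
so that $f(x,u)=|x|^{-b}g(|x|^au)$. Note that $a+b=N$ and $0<(p-1)a\le2s$. Integrals without a domain are over the whole space.

\section{Symmetry of solutions and reduction to the real line}\label{sec:sym}

\subsection{A representation formula}

\begin{lemma}\label{lem:rep}
Let $s<1$. A function is a positive solution of \eqref{Pbeta} if and only if it agrees a.e.\ with a positive solution $u\in C(\R^N\setminus\{0\})$ of \eqref{I}.
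\end{lemma}

\begin{proof}
Let $u$ solve \eqref{Pbeta} and write $f=f(\cdot,u)$. Take $\psi\in C_0^\infty(\R^N\setminus\{0\})$ with $0\le\psi\le1$ and $\psi=1$ in $B_2\setminus B_1$, and an integer $k\ge p/(p-1)$. By convexity, $(-\Delta)^s\psi^k\le k\psi^{k-1}(-\Delta)^s\psi\le C\psi^{k-1}$. Testing with $\psi^k$ gives
\[
\int u^p\psi^k\le C\int u\psi^{k-1}\le C\Big(\int u^p\psi^k\Big)^{1/p}.
\]
Thus $\int_{B_2\setminus B_1}u^p\le C$, with $C$ independent of $u$. We apply this to the dilations of $u$ and sum over dyadic annuli. For all $r>0$ we get $\int_{B_r}u\le Cr^b$ and $\int_{B_r}f\le Cr^a$, and therefore
\begin{equation}\label{tails}
\int\frac{u\,dx}{(r+|x|)^{2b}}\le Cr^{-b},\qquad \int\frac{f\,dx}{(1+|x|)^{2a}}<\infty .
\end{equation}

Let $\rho\in C_0^\infty(\R^N)$ and $\phi:=\kappa|\cdot|^{-2a}*\rho$. Then $(-\Delta)^s\phi=\rho$ and $|D^j\phi|\le C_j(1+|x|)^{-2a-j}$. Fix $\zeta\in C_0^\infty(B_2)$ with $\zeta=1$ in $B_1$, and let $\zeta_r:=\zeta(\cdot/r)$. For $\eps$ small and $R$ large,
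\[
|(-\Delta)^s(\phi\zeta_\eps)|\le\frac{C\eps^N}{(\eps+|x|)^{2b}},\qquad
|(-\Delta)^s(\phi(1-\zeta_R))|\le\frac{CR^{2s}}{(R+|x|)^{2b}}.
\]
Both bounds follow by scaling from the singular integral formula. For the second one and $|x|>4R$, use that $(-\Delta)^s(\phi(1-\zeta_R))=-(-\Delta)^s(\phi\zeta_R)$ there and that $\|\phi\zeta_R\|_{L^1}\le CR^{2s}$. Testing the equation with $\phi(\zeta_R-\zeta_\eps)$ and using \eqref{tails}, we find
\[
\int u\rho=\int f\phi(\zeta_R-\zeta_\eps)+O(\eps^a+R^{-a}).
\]
In the limit $\int u\rho=\int f\phi$, so \eqref{I} holds a.e. Its right hand side is positive, and it is continuous away from the origin because $f$ is locally bounded there.

Conversely, \eqref{I} implies the second bound in \eqref{tails}. Then Fubini's theorem gives both $(1+|x|)^{-2b}u\in L^1(\R^N)$ and the distributional equation.
\end{proof}

\subsection{Radial symmetry}
We use moving spheres in the integral form of \cite{Li}. Compare \cite{JLXu} for the local equation with a Hardy potential and \cite{CJSX} for $\vartheta=\beta=0$. We need the following result of \cite{CLO,Li}: if $\vartheta=\beta=0$, every positive solution of \eqref{I} in $L^\infty_{\rm loc}(\R^N)$ is a bubble.

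\begin{proposition}\label{prop:sym}
Let $u\in C(\R^N\setminus\{0\})$ be a positive solution of \eqref{I}. Then either $u$ is radial and radially nonincreasing, or $\vartheta=\beta=0$ and $u$ is a bubble.
\end{proposition}

\begin{proof}
Assume that the second alternative fails. Fix $x_0\ne0$ and $0<r_1<|x_0|$. For $0<r\le r_1$ put
\[
y^*:=x_0+\frac{r^2(y-x_0)}{|y-x_0|^2},\qquad u_r(y):=\Big(\frac r{|y-x_0|}\Big)^{2a}u(y^*),\qquad \Omega_r:=B_r(x_0)\setminus\{x_0,0^*\}.
\]
We split \eqref{I} along $\partial B_r(x_0)$ and invert the outer part. For $y\in\Omega_r$ this gives
\begin{equation}\label{ms}
u_r(y)-u(y)=\kappa\int_{\Omega_r}k(y,z)\big[f_r(z)-f(z,u(z))\big]\,dz,
\end{equation}
where
\begin{gather*}
0<k(y,z):=|y-z|^{-2a}-\Big(\frac r{|y-x_0|}\Big)^{2a}|y^*-z|^{-2a}\le|y-z|^{-2a},\\
f_r:=\vartheta\frac{u_r}{d^{2s}}+\frac{u_r^p}{d^\beta},\qquad d(z):=\frac{|z-x_0|^2}{r^2}\,|z^*|.
\end{gather*}
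With $\mu:=|z-x_0|^2/r^2<1$ we have $d(z)=|\mu x_0+(z-x_0)|$, so that
\[
|z|^2-d(z)^2\ge(1-\mu)|x_0|\big((1+\mu)|x_0|-2\sqrt\mu\,r\big)>0 .
\]
Hence $f_r\ge f(\cdot,u_r)$ in $\Omega_r$, and the inequality is strict unless $\vartheta=\beta=0$.

Let $D_r:=\{y\in\Omega_r:u(y)>u_r(y)\}$. Since $u$ and $1/|z|$ are bounded in $B_{r_1}(x_0)$, \eqref{ms} yields
\[
\sup_{\Omega_r}(u-u_r)^+\le C|D_r|^{2s/N}\sup_{\Omega_r}(u-u_r)^+<\infty,
\]
with $C$ independent of $r$. So $D_r$ is empty as soon as its measure is small enough.

The set $\{r\in(0,r_1]:D_r=\emptyset\}$ therefore contains all small $r$, and it is closed by continuity. We claim that it is open. If $D_r=\emptyset$, the bracket in \eqref{ms} is nonnegative. If it vanished a.e., we would have $\vartheta=\beta=0$ and $u\equiv u_r$. Then $u$ would be bounded near the origin, hence a bubble. So $u_r>u$ in $\Omega_r$. It follows that $|D_{r'}|\to0$ as $r'\to r$, which proves the claim.

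We have shown that $u\le u_r$ in $\Omega_r$ whenever $0<r<|x_0|$. Take $x_0=Re$ and $r=R-\ell$, with $|e|=1$ and $\ell>0$, and let $R\to\infty$. We get $u(y)\le u(y')$ if $y\cdot e>\ell$ and $y'\neq0$ is the reflection of $y$ in $\{x\cdot e=\ell\}$. Any two points with $0<|y'|<|y|$ are related in this way, and the conclusion follows by continuity.
\end{proof}

\subsection{An equivalent problem on the real line}
For $u(x)=|x|^{-a}v(\log|x|)$, equation \eqref{I} becomes
\begin{equation}\label{line}
v=G*g(v)\quad\text{in }\R,\qquad G(t):=\kappa\int_{\mathbb S^{N-1}}(2\cosh t-2\nu_1)^{-a}\,d\nu .
\end{equation}
The kernel $G$ is positive, even and strictly decreasing in $|t|$. The classical formula for the Riesz potential of a power \cite[Chapter I]{La} reads
\begin{equation}\label{lap}
\int G(t)e^{-zt}\,dt=\frac1{\Psi(z)},\qquad|\re z|<a .
\end{equation}
Let $X$ be the set of continuous solutions $v\ge0$ of \eqref{line}, with the topology of locally uniform convergence. It is invariant under translations and reflections. Its nonzero elements are positive, and its constant elements are $0$ and $v_*$. The \emph{orbit} of $v$ is the set of its translates.

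\begin{lemma}\label{lem:X}
The set $X$ is uniformly bounded and compact. Every $v\in X$ is of class $C^1$ and satisfies
\begin{equation}\label{harnack}
|v'|\le av,\qquad v'=G*(g'(v)v').
\end{equation}
If $v\ne0$, then $\sup v\ge v_*$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:sym}, $e^{-at}v(t)$ is nonincreasing; note that radial bubbles are also radially decreasing. The same holds for $e^{-at}v(-t)$. Hence $v$ is locally Lipschitz and $|v'|\le av$ a.e. In particular $v\ge e^{-a}v(t)$ in $[t-1,t+1]$, so \eqref{line} gives $v(t)^p\le Cv(t)$. This is the uniform bound. Compactness follows from the Arzel\`a-Ascoli theorem and dominated convergence. Differentiating \eqref{line} we get the equation for $v'$, which shows that $v'$ is continuous. Finally, $\Lambda_{N,s}\sup v\le g(\sup v)$ by \eqref{lap}.
\end{proof}

Let $M:=\sup\{g'(v(t)):v\in X,\ t\in\R\}$, and consider the class of potentials
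\[
\cQ:=\{q\in W^{1,\infty}(\R):\ 0\le q\le M,\ |q'|\le2s\,q\}.
\]
If $v_1,v_2\in X$, their difference $w$ satisfies
\begin{equation}\label{secant}
w=G*(qw),\qquad q:=\int_0^1g'\big(\tau v_1+(1-\tau)v_2\big)\,d\tau\in\cQ .
\end{equation}
Indeed, the inequality in \eqref{harnack} passes to convex combinations, so $|q'|\le(p-1)aq\le2sq$. In particular $g'(v)\in\cQ$ for $v\in X$.

\section{The linear problem}\label{sec:lin}

\subsection{The symbol and the functional setting}
With $a_k:=a+2k$ and $b_k:=b+2k$, the product formula for the Gamma function gives
\begin{equation}\label{product}
\Psi(z)=\Lambda_{N,s}\prod_{k\ge0}\frac{1-z^2/a_k^2}{1-z^2/b_k^2}.
\end{equation}
Thus $\Psi$ is even and holomorphic in $|\re z|<b$. As a function of $z^2\in(-\infty,a^2)$, it is positive and has negative derivative. We set
\[
\lambda:=\frac N2=a+s,\qquad \gamma_*:=\min\{b,a+2\}.
\]
Since $s<2$, we have $a<\lambda<\gamma_*$. The only zeros of $\Psi$ in $|\re z|<\gamma_*$ are $\pm a$, and they are simple. By Stirling's formula, $|\Psi(\gamma+i\xi)|/|\xi|^{2s}\to1$ as $|\xi|\to\infty$, uniformly for bounded $\gamma$.

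The whole linear theory depends on the next inequality.

\begin{lemma}\label{lem:symbol}
For every $\xi\in\R$ we have $m(\xi):=\re\big[(i\xi-s)\Psi(\lambda+i\xi)\big]>0$.
\end{lemma}

\begin{proof}
From \eqref{Psi} and $\Gamma(z+1)=z\Gamma(z)$,
\[
(i\xi-s)\Psi(\lambda+i\xi)=2^{2s-1}(s^2+\xi^2)\,
\frac{\Gamma(\frac{N+s+i\xi}2)}{\Gamma(\frac{N-s+i\xi}2)}\,
\frac{\Gamma(\frac{s-i\xi}2)}{\Gamma(\frac{2-s-i\xi}2)}.
\]
This number is never zero, and it is positive for $\xi=0$. As $m$ is even, we may assume $y:=\xi/2>0$. For $x>0$ let
\[
J(x):=\partial_x\im\log\Gamma(x+iy)=\sum_{k\ge0}\frac y{(x+k)^2+y^2}.
\]
This function is positive and decreasing, and $\int_x^{x+1}J=\arg(x+iy)<\pi/2$. An argument of the number above is
\[
\varphi:=\int_{(N-s)/2}^{(N+s)/2}J+\int_{s/2}^{1-s/2}J ,
\]
where the second integral is oriented. It is taken over an interval of length $|1-s|<1$, so $\varphi>-\pi/2$. It remains to see that $\varphi<\pi/2$. If $N\ge2$, the monotonicity of $J$ gives
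\[
\varphi\le\int_{1-s/2}^{1+s/2}J+\int_{s/2}^{1-s/2}J=\int_{s/2}^{1+s/2}J<\frac\pi2 .
\]
If $N=1$, then $s<1/2$, and the two intervals are centered at $1/2$ and have lengths $s$ and $1-s$. By the Poisson summation formula,
\[
J(x)+J(1-x)=\frac{\pi\sinh(2\pi y)}{\cosh(2\pi y)-\cos(2\pi x)},\qquad0<x<1 .
\]
The right hand side has mean $\pi$ and is strictly increasing in $|x-1/2|$. So the integral of $J$ over an interval of length $\ell<1$ centered at $1/2$ is less than $\ell\pi/2$, and again $\varphi<\pi/2$.
\end{proof}

For $r\ge0$ and $\gamma\in\R$ let $H^r_\gamma:=e^{\gamma t}H^r(\R)$. For $\gamma>0$ let
\[
Y^r_\gamma:=H^r_\gamma+H^r_{-\gamma}=\cosh(\gamma t)H^r(\R),\qquad Z^r_\gamma:=H^r_\gamma\cap H^r_{-\gamma},\qquad Y:=Y_\lambda^{1+2s}.
\]
These spaces carry their natural norms, and $C_0^\infty(\R)$ is dense in each of them. The embedding $Y_\gamma^{1+2s}\subset Y^1_{\gamma'}$ is compact for $\gamma<\gamma'$.

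For $|\gamma|<b$ we define $P:H^{r+2s}_\gamma\to H^r_\gamma$ by requiring that $e^{-\gamma t}Pe^{\gamma t}$ be the Fourier multiplier $\Psi(\gamma+i\xi)$. This is the fractional Laplacian in logarithmic variables, see \cite{DG}. By Cauchy's theorem, its action on $C_0^\infty(\R)$ does not depend on $\gamma$. So $P$ is also well defined from $Y^{r+2s}_\gamma$ to $Y^r_\gamma$. It commutes with translations and reflections, and
\[
\int\psi\,P\phi=\int\phi\,P\psi\qquad\text{for }\phi\in H^{2s}_\gamma,\ \psi\in H^{2s}_{-\gamma}.
\]
In particular $Pe^{zt}=\Psi(z)e^{zt}$ for $|\re z|<b$. If $|\gamma|<a$, then by \eqref{lap} the inverse of $P$ is the convolution with $G$.

We shall move between different weights as in \cite{ACDFGW}. Let $\mu\in\R$ and $-b<\gamma_1<\gamma_2<b$. Suppose that $\Psi-\mu$ has no zeros on the lines $\re z=\gamma_i$, and only simple zeros $z_j$ between them. Then $P-\mu:H^{1+2s}_{\gamma_i}\to H^1_{\gamma_i}$ has an inverse $(P-\mu)^{-1}_{\gamma_i}$, and
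\begin{equation}\label{residue}
(P-\mu)^{-1}_{\gamma_2}\rho-(P-\mu)^{-1}_{\gamma_1}\rho=\sum_j\frac{e^{z_jt}}{\Psi'(z_j)}\int e^{-z_j\tau}\rho(\tau)\,d\tau,\qquad\rho\in H^1_{\gamma_1}\cap H^1_{\gamma_2}.
\end{equation}
For $\rho\in C_0^\infty(\R)$ this is the residue theorem, and the general case follows by density.

\subsection{A Pohozaev type estimate}

\begin{proposition}\label{prop:iso}
For every $q\in\cQ$, the operators $P-q:H^{1+2s}_{\pm\lambda}\to H^1_{\pm\lambda}$ are isomorphisms. Their inverses $R_q^\pm$ are bounded uniformly in $q$.
\end{proposition}

\begin{proof}
By reflection it is enough to consider $+\lambda$. Let $L$ be the multiplier $\Psi(\lambda+i\xi)$, which is an isomorphism from $H^{r+2s}(\R)$ onto $H^r(\R)$. Let $\phi\in H^{1+2s}(\R)$ be real and $\rho:=L\phi-q\phi$. We multiply by $-(\phi'+s\phi)$ and integrate. With the unitary Fourier transform, we get
\[
\int m|\hat\phi|^2\,d\xi+\int\Big(sq-\frac{q'}2\Big)\phi^2\,dt=\int(\rho'-s\rho)\phi\,dt .
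\]
The second term is nonnegative because $q\in\cQ$. Hence $\int m|\hat\phi|^2\le C\|\rho\|_{H^1}\|\phi\|_{L^2}$. The equation also gives $\|\phi\|_{H^{2s}}\le C(\|\phi\|_{L^2}+\|\rho\|_{L^2})$. We use the first bound and Lemma \ref{lem:symbol} for $|\xi|\le R$, and the second bound for $|\xi|>R$:
\[
\|\phi\|_{L^2}^2\le C_R\|\rho\|_{H^1}\|\phi\|_{L^2}+CR^{-4s}\big(\|\phi\|_{L^2}^2+\|\rho\|_{L^2}^2\big).
\]
Fixing $R$ large, we obtain $\|\phi\|_{L^2}\le C\|\rho\|_{H^1}$. Moreover $\|\phi\|_{H^{1+2s}}\le C(\|\phi\|_{H^1}+\|\rho\|_{H^1})$, so by interpolation
\[
\|\phi\|_{H^{1+2s}}\le C\|(L-q)\phi\|_{H^1},
\]
with $C$ independent of $q\in\cQ$. Since $\tau q\in\cQ$ for $0\le\tau\le1$, the method of continuity completes the proof.
\end{proof}

\subsection{The space of solutions}
For $q\in\cQ$ we define
\[
\cN_q:=\{w\in Y:\ Pw=qw\}.
\]
Fix a smooth nondecreasing $\chi$ with $\chi=0$ in $(-\infty,-1]$ and $\chi(-t)=1-\chi(t)$, and let
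\[
Kw:=P(\chi w)-\chi Pw=(1-\chi)P(\chi w)-\chi P\big((1-\chi)w\big).
\]
The second expression shows that $K:Y^{r+2s}_\gamma\to Z^r_\gamma$ is bounded for $0<\gamma<b$. Thus
\[
\omega(\phi,\psi):=\int\psi\,K\phi
\]
is a bounded bilinear form on $Y^{2s}_\lambda\times Y^0_\lambda$. It is antisymmetric on $C_0^\infty(\R)$, hence on $Y^{2s}_\lambda$. For $s=1$ it is an average of the usual Wronskian.

\begin{proposition}\label{prop:dim}
Let $q\in\cQ$.
\begin{itemize}
\item[(i)] The space $\cN_q$ has dimension two.
\item[(ii)] If $w_1,w_2\in\cN_q$ and $\omega(w_1,w_2)=0$, then $w_1$ and $w_2$ are linearly dependent.
\item[(iii)] Let $q_n\in\cQ$ converge to $q$ locally uniformly, and let $w_n\in\cN_{q_n}$ with $\|w_n\|_Y=1$. Then a subsequence of $w_n$ converges, weakly in $Y$ and locally uniformly, to a nonzero element of $\cN_q$.
\end{itemize}
\end{proposition}

\begin{proof}
The operator $S_q:=R^+_q-R^-_q$ maps $Z^1_\lambda$ into $\cN_q$. If $w\in\cN_q$, then $P-q$ sends both $\chi w\in H^{1+2s}_\lambda$ and $(\chi-1)w\in H^{1+2s}_{-\lambda}$ to $Kw$. Hence
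\begin{equation}\label{proj}
w=S_qKw\qquad\text{for all }w\in\cN_q .
\end{equation}
For $q=0$ the same argument works with any $\gamma\in(a,\gamma_*)$ in place of $\lambda$. Together with \eqref{residue}, it shows that
\begin{equation}\label{free}
P:Y^{1+2s}_\gamma\to Y^1_\gamma\ \text{ is onto, with kernel }\operatorname{span}\{e^{at},e^{-at}\}.
\end{equation}

(i) By \eqref{proj}, $S_{\tau q}K$ is a projection of $Y$ onto $\cN_{\tau q}$. By Proposition \ref{prop:iso} it depends continuously on $\tau\in[0,1]$ in the operator norm. So its rank is constant, and for $\tau=0$ it is two.

(ii) The operators $R_q^+$ and $R_q^-$ are transposes of each other. So for $w\in\cN_q$ and $\rho\in C_0^\infty(\R)$, \eqref{proj} gives
\[
\int\rho w=-\int(S_q\rho)\,Kw=-\omega(w,S_q\rho).
\]
Thus $\omega$ is a nonzero antisymmetric form on the plane $\cN_q$, which proves (ii).

(iii) Fix $\gamma\in(\lambda,\gamma_*)$. Along a subsequence, $w_n\to w$ weakly in $Y$, strongly in $Y^1_\gamma$ and locally uniformly. Then $w\in\cN_q$. Suppose that $w=0$. Then $Pw_n=q_nw_n\to0$ in $Y^1_\gamma$. The operator in \eqref{free} is Fredholm and $w_n\rightharpoonup0$, so $w_n\to0$ strongly in $Y^{1+2s}_\gamma$. Hence $Kw_n\to0$ in $Z^1_\gamma\subset Z^1_\lambda$. Now \eqref{proj} and the uniform bound in Proposition \ref{prop:iso} give $\|w_n\|_Y\to0$, a contradiction.
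\end{proof}

We now go back to $X$. If $q\in\cQ$ and $w$ is continuous, then
\begin{equation}\label{member}
|w|\le1+|t|\ \text{ and }\ w=G*(qw)\quad\Longrightarrow\quad w\in\cN_q\ \text{ and }\ \|w\|_{Y^{1+2s}_{a/2}}\le C .
\end{equation}
Indeed, $w\in Y^0_{a/2}$, and $w\mapsto G*(qw)$ is bounded from $Y^r_{a/2}$ to $Y^{r+2s}_{a/2}$ for $0\le r\le1$.

By \eqref{harnack} and \eqref{secant}, this applies, up to a fixed factor, to the elements of $X$, to their differences and to their derivatives. So every $v\in X$ lies in $Y$ and satisfies
\[
Pv=g(v),\qquad v'\in\cN_{g'(v)}.
\]
Moreover, convergence in $X$ implies weak convergence in $Y$ and strong convergence in $Y^1_\lambda$. Finally, \eqref{secant} and Proposition \ref{prop:dim}(iii) give the following.

\begin{lemma}\label{lem:tangent}
Let $v_n\ne\tilde v_n$ be two sequences in $X$ with the same limit $v$. Then a subsequence of $(v_n-\tilde v_n)/\|v_n-\tilde v_n\|_Y$ converges, weakly in $Y$ and locally uniformly, to a nonzero element of $\cN_{g'(v)}$.
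\end{lemma}

\section{Classification of solutions and proof of Theorems \ref{th:class} and \ref{th:general}}\label{sec:class}

\subsection{A conserved energy}
Hamiltonians for radial nonlocal equations were introduced in \cite{DG,ACDFGW}. We use a version that needs no extension:
\begin{equation}\label{energy}
\E(v):=\frac12\,\omega(v',v)+\int\chi'\Big(F(v)-\frac12vg(v)\Big)dt,\qquad v\in X .
\end{equation}
Note that $\E(0)=0$ and $\E(v_*)=h_*<0$.

\begin{lemma}\label{lem:energy}
The function $\E$ is continuous on $X$ and invariant under translations and reflections. If $v_1,v_2\in X$, $w:=v_1-v_2$ and $y:=(v_1+v_2)/2$, then
\begin{equation}\label{dE}
\big|\E(v_1)-\E(v_2)-\omega(y',w)\big|\le M\int\chi'w^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $v_n\to v$ in $X$, then $v_n'\to v'$ in $Y^0_\lambda$ and $Kv_n\rightharpoonup Kv$ in $Z^0_\lambda$. Since $\omega(v',v)=-\int v'Kv$, the function $\E$ is continuous. It is invariant under $t\mapsto-t$ because $\chi(-t)=1-\chi(t)$.

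For $\phi,\psi\in C_0^\infty(\R)$ we have $(K\phi)'=K\phi'+P(\chi'\phi)-\chi'P\phi$, and therefore
\[
\omega(\phi',\psi)+\omega(\phi,\psi')=\int\chi'(\psi P\phi-\phi P\psi).
\]
By density this holds for $\phi,\psi\in Y$. It follows that
\[
\omega(v_1',v_1)-\omega(v_2',v_2)=\omega(y',w)+\omega(w',y)=2\omega(y',w)+\int\chi'(yPw-wPy).
\]
Also $v_1g(v_1)-v_2g(v_2)=yPw+wPy$ and $2Py=g(v_1)+g(v_2)$. Hence
\[
\E(v_1)-\E(v_2)=\omega(y',w)+\int\chi'\Big(F(v_1)-F(v_2)-w\,\frac{g(v_1)+g(v_2)}2\Big).
\]
This gives \eqref{dE}, since $0\le g'\le M$ between $v_1$ and $v_2$.

Finally, take $v_1=v(\cdot+\tau)$ and $v_2=v$. As $\tau\to0$, both $w/\tau$ and $y'$ tend to $v'$ in $Y$. So the derivative of $\tau\mapsto\E(v(\cdot+\tau))$ at $0$ is $\omega(v',v')=0$. This holds for every $v\in X$, which proves the invariance under translations.
\end{proof}

\subsection{Local rigidity}
We describe $X$ near a nonconstant solution, near $0$ and near $v_*$.

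\begin{lemma}\label{lem:rigid}
Let $v\in X$ be nonconstant, and let $v_n,\tilde v_n\to v$ in $X$ with $\E(v_n)=\E(\tilde v_n)$. Then, for large $n$, $\tilde v_n=v_n(\cdot+\tau_n)$ with $\tau_n\to0$.
\end{lemma}

\begin{proof}
Choose $t_0$ with $v'(t_0)\ne0$. By the intermediate value theorem, for large $n$ there are $\tau_n\to0$ such that $w_n:=v_n(\cdot+\tau_n)-\tilde v_n$ vanishes at $t_0$. Suppose that $w_n\not\equiv0$ along a subsequence. Lemma \ref{lem:tangent} gives a limit $w\in\cN_{g'(v)}\setminus\{0\}$ of $w_n/\|w_n\|_Y$, and $w(t_0)=0$. By \eqref{dE},
\[
\Big|\int y_n'\,Kw_n\Big|\le C\|w_n\|_Y\max_{[-1,1]}|w_n|=o(\|w_n\|_Y),
\]
where $y_n'\to v'$ in $Y^0_\lambda$. Thus $\omega(w,v')=0$. By Proposition \ref{prop:dim}(ii), $w$ is a nonzero multiple of $v'$, which contradicts $w(t_0)=0$.
\end{proof}

\begin{lemma}\label{lem:zero}
If $v_1,v_2\in X\setminus\{0\}$ tend to zero as $t\to+\infty$, then they are translates of each other.
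\end{lemma}

\begin{proof}
We have $g'(0)=\vartheta$, and $\cN_\vartheta=\operatorname{span}\{e^{\sigma t},e^{-\sigma t}\}$ by Proposition \ref{prop:dim}(i). A nonzero element $w$ of this space has at most one zero and satisfies $w(-1)+w(1)=2w(0)\cosh\sigma$. Therefore
\begin{equation}\label{convex}
|w(-1)|+|w(1)|>2|w(0)| .
\end{equation}
By Lemma \ref{lem:tangent}, there is a neighborhood $\mathcal U$ of $0$ in $X$ such that \eqref{convex} holds for the difference of any two distinct elements of $\mathcal U$.

Choose $t_1,t_2$ so large that $v_i(\cdot+t)\in\mathcal U$ for all $t\ge t_i$, and such that $v_1(t_1)=v_2(t_2)$. Let $w:=v_1(\cdot+t_1)-v_2(\cdot+t_2)$. If $w\not\equiv0$, then \eqref{convex} applies to $w(\cdot+k)$ for every integer $k\ge1$. So the nonnegative sequence $|w(k)|$, $k\ge0$, is strictly convex and starts from $0$. Such a sequence is unbounded, a contradiction.
\end{proof}

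Since $g'(v_*)>\Lambda_{N,s}$, there is a unique $\xi_0>0$ with $\Psi(i\xi_0)=g'(v_*)$. By Proposition \ref{prop:dim}(i),
\[
\cN_{g'(v_*)}=\operatorname{span}\{\cos\xi_0t,\ \sin\xi_0t\}.
\]
We denote by $\bar v(t)$ the mean of $v$ over the interval of length $\pi/\xi_0$ centered at $t$. This operation turns locally uniform convergence into $C^1_{\rm loc}$ convergence, and $\bar w=\frac2\pi w$ for $w\in\cN_{g'(v_*)}$.

\begin{lemma}\label{lem:center}
There is a neighborhood $\mathcal V$ of $v_*$ in $X$ such that:
\begin{itemize}
\item[(i)] the map $v\mapsto(\bar v(0),\bar v'(0))$ is injective on $\mathcal V$;
\item[(ii)] every $v\in\mathcal V\setminus\{v_*\}$ is periodic and satisfies $\max\bar v>v_*$.
\end{itemize}
\end{lemma}

\begin{proof}
If (i) failed in every neighborhood, Lemma \ref{lem:tangent} would give a nonzero $w\in\cN_{g'(v_*)}$ with $w(0)=w'(0)=0$. This is impossible.

For (ii), let $v_n\to v_*$ with $v_n\ne v_*$. It is enough to prove the two properties along a subsequence. By Lemma \ref{lem:tangent}, we may assume that positive multiples of $\bar v_n-v_*$ converge in $C^1_{\rm loc}$ to $\cos\xi_0(t-t_0)$ for some $t_0$. So, for large $n$, $\sup\bar v_n>v_*$ and $\bar v_n$ has critical points $t_n^1\to t_0$ and $t_n^2\to t_0+\pi/\xi_0$. The solutions $v_n(t_n^j+\cdot)$ and $v_n(t_n^j-\cdot)$ tend to $v_*$ and have the same image under the map in (i). Hence they coincide. Being symmetric about two distinct points, $v_n$ is periodic. (This reflection argument is the one of \cite{FK}.)
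\end{proof}

In what follows, constants count as periodic functions.

\begin{proposition}\label{prop:dich}
If $v\in X$ is not periodic, then $v(t)\to0$ as $|t|\to\infty$ and $\E(v)=0$. There is at most one orbit of such solutions.
\end{proposition}

\begin{proof}
Let $|t_n|\to\infty$ and $v(\cdot+t_n)\to\tilde v$, so that $\E(\tilde v)=\E(v)$. If $\tilde v$ were nonconstant, Lemma \ref{lem:rigid} would give $v(\cdot+t_n+\tau_n)=\tilde v$ for all large $n$, and $v$ would be periodic. If $\tilde v=v_*$, then $v$ would be periodic by Lemma \ref{lem:center}. So $\tilde v=0$, and the first assertion follows from the compactness of $X$. The second one is Lemma \ref{lem:zero}.
\end{proof}

\subsection{Continuation of periodic solutions}
Let $\T:=\R/\mathbb Z$. A positive continuous function $v=V(\cdot/T)$, with $V$ defined on $\T$, belongs to $X$ if and only if
\begin{equation}\label{per}
V=\mathcal G_T\,g(V),
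\end{equation}
where $\mathcal G_T$ multiplies the $k$-th Fourier coefficient by $1/\Psi(2\pi ik/T)$. This operator gains $2s$ derivatives. So it is compact on $H^3(\T)$, and the periodic elements of $X$ are smooth.

By \eqref{product}, $|\Psi|\ge\Lambda_{N,s}$ where $\re z^2\le0$. Cauchy's estimates then show that $\xi^j\partial_\xi^j(1/\Psi(i\xi))$ is bounded for each $j$. Hence $\mathcal G_T$ depends smoothly on $T>0$ in the operator norm.

\begin{lemma}\label{lem:cont}
Let $v\in X$ be periodic and nonconstant, and let $h_0:=\E(v)$. For $h$ near $h_0$ there are $(V^h,T^h)\in C^2(\T)\times(0,\infty)$, continuous in $h$, such that $V^h(\cdot/T^h)$ belongs to $X$, has energy $h$ and least period $T^h$, and equals $v$ for $h=h_0$.
\end{lemma}

\begin{proof}
After a translation, $v'(0)\ne0$. Let $T_0$ be the least period of $v$, and write $v=V_0(\cdot/T_0)$. For positive $V\in H^3(\T)$ with $V(0)=V_0(0)$, $T>0$ and $\mu\in\R$, set
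\[
\Phi(V,T,\mu):=V-\mathcal G_Tg(V)-\mu V_0'\in H^3(\T).
\]
Its differential $D$ at $(V_0,T_0,0)$ is Fredholm of index one. As $\mathcal G_T$ is symmetric and commutes with derivatives,
\begin{equation}\label{unfold}
\int_\T\Phi(V,T,\mu)\,(g(V))'=-\mu\int_\T g'(V)V'V_0' .
\end{equation}
The last integral is positive for $V$ near $V_0$. So the zeros of $\Phi$ near $(V_0,T_0,0)$ have $\mu=0$. Differentiating \eqref{unfold}, we see also that every $(\dot V,\dot T,\dot\mu)\in\ker D$ has $\dot\mu=0$.

Given such an element, let $y_\eps(t):=(V_0+\eps\dot V)\big(t/(T_0+\eps\dot T)\big)$. Then $y_\eps-G*g(y_\eps)=o(\eps)$ uniformly. By dominated convergence, the function
\[
w(t):=\partial_\eps y_\eps(t)\big|_{\eps=0}=\dot V(t/T_0)-\frac{\dot T}{T_0}\,t\,v'(t)
\]
solves $w=G*(g'(v)w)$. By \eqref{member}, it belongs to $\{w\in\cN_{g'(v)}:w(0)=0\}$. This space has dimension one, because $v'\in\cN_{g'(v)}$ and $v'(0)\neq0$. The map $(\dot V,\dot T)\mapsto w$ is injective, since $tv'$ is unbounded. Hence $\dim\ker D\le1$. As the index is one, $D$ is onto and has a one-dimensional kernel.

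The implicit function theorem now gives an injective continuous curve $(V_\eps,T_\eps)$ of solutions of \eqref{per} through $(V_0,T_0)$, with $V_\eps(0)=V_0(0)$. Put $v^\eps:=V_\eps(\cdot/T_\eps)\in X$. For small $\eps$ its least period is $T_\eps$. Otherwise, in the limit, $V_0$ would be constant or would have period $1/k$ for some integer $k\ge2$.

We claim that $\eps\mapsto\E(v^\eps)$ is injective near $0$. Let $\eps_n,\eps_n'\to0$ with $\E(v^{\eps_n})=\E(v^{\eps'_n})$. By Lemma \ref{lem:rigid}, $v^{\eps_n'}=v^{\eps_n}(\cdot+\tau_n)$ with $\tau_n\to0$. The functions $v^{\eps_n}$ and $v^{\eps_n'}$ agree at $0$ and are strictly monotone in a fixed neighborhood of $0$. So $\tau_n=0$, and thus $\eps_n=\eps_n'$, for large $n$. This proves the claim. Being continuous and injective, the energy can be taken as the parameter of the curve.
\end{proof}

\begin{lemma}\label{lem:bif}
There is a nonconstant even periodic $v\in X$ with exactly two critical points in each period.
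\end{lemma}

\begin{proof}
We consider \eqref{per} in the even functions of $H^3(\T)$, where $V=v_*$ is a solution for all $T$. The linearization multiplies $\cos2\pi kx$ by $1-g'(v_*)/\Psi(2\pi ik/T)$. At $T=2\pi/\xi_0$ this factor vanishes only for $k=1$, and its derivative in $T$ is then nonzero. The Crandall-Rabinowitz theorem \cite{CR} gives solutions $V=v_*+\eps\cos2\pi x+o(\eps)$ in $H^3(\T)\subset C^2(\T)$. For small $\eps\neq0$ they have the required properties.
\end{proof}

\begin{lemma}\label{lem:hopf}
Let $v\in X$ be nonconstant, even, $T$-periodic and nonincreasing in $[0,T/2]$. Then $v'<0$ in $(0,T/2)$ and $v''(0)<0<v''(T/2)$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closed cone of odd $T$-periodic functions in $L^2_{\rm loc}(\R)$ that are nonnegative in $(0,T/2)$. By \eqref{product},
\[
\frac{\Lambda_{N,s}}{\Psi(i\xi)}=\prod_{k\ge0}\frac{a_k^2}{b_k^2}\Big(1+\frac{b_k^2-a_k^2}{a_k^2+\xi^2}\Big).
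\]
On odd $T$-periodic functions, $(a_k^2-\partial_t^2)^{-1}$ acts as the Dirichlet resolvent of $(0,T/2)$. So every factor is a multiplier that preserves $\mathcal C$. The factors lie in $(0,1]$, so the partial products converge strongly. We apply this to $-v'=G*(-g'(v)v')$ and separate the factor $k=0$. We obtain
\[
-v'=\phi+(b^2-a^2)(a^2-\partial_t^2)^{-1}\phi\qquad\text{for some }\phi\in\mathcal C\setminus\{0\}.
\]
The last term is at least a positive multiple of $t(T/2-t)$ in $(0,T/2)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorems \ref{th:class} and \ref{th:general}}
By Lemma \ref{lem:rep} and Proposition \ref{prop:sym}, it is enough to describe $X$. Let $X_h:=\{v\in X:\E(v)=h\}$.

\smallskip
\noindent\emph{Step 1: the number $n(h)$ of orbits in $X_h$ is finite and locally constant for $h\notin\{h_*,0\}$.}
Let $h_0\notin\{h_*,0\}$. The set $X_{h_0}$ is compact and, by Proposition \ref{prop:dich}, consists of nonconstant periodic functions. Each orbit is open in it by Lemma \ref{lem:rigid}. So $n(h_0)$ is finite.

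Lemma \ref{lem:cont} continues each of these orbits to all energies $h$ near $h_0$. The continued orbits remain distinct, because they converge to disjoint compact sets as $h\to h_0$. They also exhaust $X_h$ for $h$ near $h_0$. Indeed, let $v_n\in X_{h_n}$ with $h_n\to h_0$. A subsequence converges to a point of $X_{h_0}$. By Lemma \ref{lem:rigid}, its terms eventually lie on the continuation of the orbit of that point.

\smallskip
\noindent\emph{Step 2: the range of the energy.}
Since $\E$ is bounded, Step 1 gives $n(h)=0$ for $h\notin[h_*,0]$. By Lemma \ref{lem:cont}, all nonconstant periodic solutions must then have energy in the open interval $(h_*,0)$. With Proposition \ref{prop:dich}, this shows that $X_{h_*}=\{v_*\}$, and that $X_0\setminus\{0\}$ is the set of nonperiodic solutions.

By compactness, the sets $X_h$ shrink to $v_*$ as $h\downarrow h_*$. The convergence is uniform on $\R$, because these sets are invariant under translations.

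\smallskip
\noindent\emph{Step 3: $n=1$ in $(h_*,0)$.}
The function $n$ is constant in this interval, and it is positive by Lemma \ref{lem:bif}. Choose $h_1\in(h_*,0)$ such that $X_h\subset\mathcal V$ for $h_*<h<h_1$. Among the solutions with these energies, the number $\max\bar v$ determines the orbit. To see this, move a maximum point of $\bar v$ to the origin and apply Lemma \ref{lem:center}(i).

Let $\mu_-(h)$ and $\mu_+(h)$ be the least and the greatest value of $\max\bar v$ on $X_h$. On $(h_*,h_1)$ these functions are continuous by Step 1 and larger than $v_*$ by Lemma \ref{lem:center}(ii). They tend to $v_*$ as $h\downarrow h_*$. So, for $h$ close to $h_*$, there is $h'\in(h_*,h_1)$ with $\mu_+(h)=\mu_-(h')$. The two corresponding orbits coincide, hence $h'=h$. Therefore $\mu_+(h)=\mu_-(h)$ and $n(h)=1$.

We call $T_h$ the least period of the elements of $X_h$. It is continuous in $h$ by Lemma \ref{lem:cont}.

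\smallskip
\noindent\emph{Step 4: the shape of the periodic solutions.}
If $v\in X_h$ with $h\in(h_*,0)$, then $v(-\,\cdot)\in X_h$ is a translate of $v$. So $v$ is symmetric about some point $t_0$, and hence also about $t_0+T_h/2$.

Let $\mathcal I$ be the set of $h\in(h_*,0)$ for which $X_h$ contains an even function that is nonincreasing in $[0,T_h/2]$. It is closed in $(h_*,0)$ by compactness, and nonempty by Lemma \ref{lem:bif}. If $h_0\in\mathcal I$, then by Lemmas \ref{lem:hopf} and \ref{lem:cont} the solutions with energy near $h_0$ have exactly two critical points per period. These must be their centers of symmetry, so $\mathcal I$ is open. Thus $\mathcal I=(h_*,0)$.

By Lemma \ref{lem:hopf}, $X_h$ has exactly one element $v_h$ with a maximum at $0$, and it is as in (ii). This uniqueness and the compactness of $X$ give the continuity of $h\mapsto v_h$.

\smallskip
\noindent\emph{Step 5: the zero level.}
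Let $Q$ be the limit of $v_h$ along some sequence $h\uparrow0$. It is even, $\E(Q)=0$, and $Q(0)\ge v_*$ by Lemma \ref{lem:X}. By Step 2, $Q$ is not periodic. This forces $T_h\to\infty$ along the sequence, so $Q$ is nonincreasing in $[0,\infty)$.

By Proposition \ref{prop:dich}, $Q$ vanishes at infinity and $X_0\setminus\{0\}$ is its orbit. As $Q$ is the only even function in this orbit, it does not depend on the sequence. Finally, for $t>0$,
\[
Q'(t)=\int_0^\infty\big(G(t-\tau)-G(t+\tau)\big)\,g'(Q(\tau))\,Q'(\tau)\,d\tau<0 .
\]
The proof is complete.\qed

\section{Asymptotic analysis and proof of Theorems \ref{th:unique} and \ref{th:asym}}\label{sec:asym}

In this section $0<s<1$, $\vartheta>0$ and $\beta=0$. Thus $p=b/a$, $\sigma<a$ and $p\sigma<b$. We set
\[
U(x):=|x|^{-a}Q(\log|x|).
\]

\subsection{Exponential decay and proof of Theorem \ref{th:unique}}
Let $t_n\to+\infty$, and apply Lemma \ref{lem:tangent} to $Q(\cdot+t_n)$ and $0$. Any limit that it provides is a nonzero, nonnegative and nonincreasing element of $\operatorname{span}\{e^{\sigma t},e^{-\sigma t}\}$. So it is a positive multiple of $e^{-\sigma t}$. It follows that $Q(t+1)/Q(t)\to e^{-\sigma}$ as $t\to+\infty$. Together with \eqref{harnack}, this gives
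\begin{equation}\label{decay}
Q(t)+|Q'(t)|\le C_\gamma\, e^{-\gamma|t|}\qquad\text{for every }\gamma<\sigma .
\end{equation}

By \eqref{decay}, $f(x,U)=|x|^{-b}g(Q(\log|x|))$ belongs to $L^{2N/(N+2s)}(\R^N)$, which embeds in the dual of $\dot H^s(\R^N)$. So \eqref{I} shows that $U\in\dot H^s(\R^N)$ and that $U$ is a weak solution. It is invariant under the Kelvin transform because $Q$ is even.

The solutions of types (i) and (ii) in Theorem \ref{th:class} are bounded below by positive multiples of $|x|^{-a}$. They are therefore not in $L^{2_s^*}(\R^N)$. Hence every positive solution in $\dot H^s(\R^N)$ is a dilation of $U$.\qed

\subsection{Proof of Theorem \ref{th:asym}}
We first check that the only zeros of $\Psi-\vartheta$ in $|\re z|<b$ are $\pm\sigma$. Since $s<1$, the intervals $[a_k^2,b_k^2]$ are disjoint. If $z^2\notin\R$, the argument of the product \eqref{product} is, up to sign, the sum of the angles under which these intervals are seen from $z^2$. This sum lies in $(0,\pi)$, so $\Psi(z)$ is not real. On the imaginary axis $\Psi\ge\Lambda_{N,s}$. On the real axis, $\Psi'<0$ in $(0,a)$ and $\Psi\le0$ in $[a,b)$. This proves the claim. It also shows that the zeros $\pm\sigma$ are simple and that $\Psi(p\sigma)<\vartheta$.

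Now \eqref{residue}, with $\gamma_2=0$ and $\gamma_1=-\gamma$, gives the following. If $\sigma<\gamma<b$, $y\in H^{1+2s}(\R)$ and $(P-\vartheta)y\in H^1_{-\gamma}$, then
\begin{equation}\label{shift}
y-\frac{e^{-\sigma t}}{|\Psi'(\sigma)|}\int e^{\sigma\tau}(P-\vartheta)y\,d\tau\ \in\ H^{1+2s}_{-\gamma}.
\end{equation}
By \eqref{decay}, $Q=G*g(Q)\in H^{1+2s}(\R)$, and $(P-\vartheta)Q=Q^p\in H^1_{-\gamma}$ for $\gamma\in(\sigma,p\sigma)$. Fix such a $\gamma$ and let $\delta:=\gamma-\sigma$. Then \eqref{shift} gives
\[
Q=Ae^{-\sigma t}(1+\rho),\qquad e^{\delta t}\rho\in H^1(0,\infty),\qquad A=\frac1{|\Psi'(\sigma)|}\int e^{\sigma\tau}Q^p\,d\tau .
\]
In polar coordinates, this is the constant $A$ of the statement.

It follows that $e^{\delta t}\big((1+\rho)^p-1\big)\in H^1(0,\infty)$. Fix $\eps\in(0,\delta)$ such that $\gamma':=p\sigma+\eps<b$, and let $y:=Q+B\chi e^{-p\sigma t}$. By the definition of $B$ and the mapping properties of $K$,
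\[
(P-\vartheta)y=\big(Q^p-A^p\chi e^{-p\sigma t}\big)+B\,K(e^{-p\sigma t})\in H^1_{-\gamma'} .
\]
A second application of \eqref{shift} gives $y=A'e^{-\sigma t}+O(e^{-\gamma't})$ as $t\to+\infty$, and necessarily $A'=A$. Since $Q$ is even,
\[
Q(t)=Ae^{-\sigma|t|}-Be^{-p\sigma|t|}+O\big(e^{-(p\sigma+\eps)|t|}\big)\qquad\text{as }|t|\to\infty .
\]
As $a-\sigma=\alpha$, $a+\sigma=N-2s-\alpha$ and $(p-1)\sigma=2s\eta$, this gives both expansions of $U$.\qed

\end{document}
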